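\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Critical Behaviour of Kawasaki Dynamics in Five and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Kawasaki dynamics, the spin exchange dynamics for the Ising model, in a box of radius $L$ in $\Z^d$. Above the critical temperature its relaxation time is known to be of order $L^2$. For every $d\geq 5$ we show that at the critical temperature it is $O(L^4)$, for any boundary condition and any magnetization, and that this order is attained with free boundary conditions near zero magnetization. This proves the predicted value $z=4$ of the dynamical critical exponent. We also determine the crossover from $L^2$ to $L^4$, up to constants.
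\end{abstract}

\section{Introduction}

Kawasaki dynamics \cite{kaw} is the basic stochastic model of a binary mixture. Each site of a lattice carries a spin $+1$ or $-1$, and neighbouring spins trade places at rates that make the Ising measure reversible. Since the total magnetization is conserved, a local excess of one spin can disappear only by being carried somewhere else.

Under strong spatial mixing, the relaxation time in a box of radius $L$ is of order $L^2$ \cite{ly,cm}, and strong spatial mixing holds for all $\beta<\beta_c$ \cite{dss}. The constants in these results degenerate as $\beta\uparrow\beta_c$. At $\beta_c$, the theory of dynamic critical phenomena predicts a relaxation time $L^z$ with $z=4-\eta$, where $\eta$ is the anomalous exponent of the two-point function; this is ``model B'' of \cite{hh}. Above four dimensions the prediction is $z=4$. The closest rigorous results are the following. Spohn and Yau \cite{sy} showed that the bulk diffusivity is comparable to the inverse compressibility, which supports the prediction but does not bound the relaxation time. For the non-conservative Glauber dynamics, polynomial bounds at $\beta_c$, with exponents that are not sharp, were proved for $d=2$ in \cite{ls} and for $d\geq5$ in \cite{bd}. We know of no earlier determination of the order of the relaxation time of critical Kawasaki dynamics on $\Z^d$, for any $d\geq 2$.

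The model is as follows. Let $\Lambda=\{-L,\dots,L\}^d$ with $L\geq1$, let $N=|\Lambda|$, and for $\sigma\in\{-1,1\}^\Lambda$ let $M=\sum_x\sigma_x$. Given $h\in\R^\Lambda$, and an integer $k$ with $|k|<N$ and $k\equiv N \bmod 2$, define
\[
\mu_{\beta,h}(\sigma)\propto\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\ip h\sigma\Big),\qquad \nu_{\beta,h}=\mu_{\beta,h}(\,\cdot\mid M=k),
\]
where the sum is over the nearest-neighbour edges $xy$ of $\Lambda$. A \emph{boundary condition} $\omega\in\{-1,0,1\}^{\Z^d\setminus\Lambda}$ corresponds to the field $h_x=\beta\sum_{y\notin\Lambda,\,y\sim x}\omega_y$, and it is \emph{free} if $\omega\equiv0$. Write $\nu$ for $\nu_{\beta,h}$, and $\sigma^{xy}$ for $\sigma$ with the spins at $x$ and $y$ exchanged. There is one type of transition.
\begin{itemize}
\item For each edge $xy$ of $\Lambda$, $\sigma\rightarrow\sigma^{xy}$ at rate $\nu(\sigma^{xy})/(\nu(\sigma)+\nu(\sigma^{xy}))$.
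\end{itemize}
The \emph{relaxation time} $\trel$ is the inverse spectral gap of this chain. The rates are bounded above and below, so with $\nabla_{xy}f(\sigma)=f(\sigma^{xy})-f(\sigma)$,
\begin{equation}\label{eqgap}
\trel\asymp\sup_f\frac{\Var_\nu f}{\mathcal E(f)},\qquad \mathcal E(f)=\sum_{xy}\nu\big((\nabla_{xy}f)^2\big).
\end{equation}

\begin{theorem}\label{main}
Let $d\geq5$ and $0\leq\beta\leq\beta_c$, and set $\epsilon=L^{-2}+\beta_c-\beta$. There are $c,C>0$, depending only on $d$, so that
\begin{itemize}
\item for every boundary condition and every $k$, $\trel\leq CL^2/\epsilon$, and
\item if the boundary condition is free, $\epsilon\leq c$ and $|k|\leq\sqrt{N/\epsilon}$, then $\trel\geq cL^2/\epsilon$.
\end{itemize}
\end{theorem}
At $\beta=\beta_c$ both bounds are of order $L^4$. We do not treat $d\leq4$, nor the sharp order of the total variation mixing time.

The order can be guessed as follows. The susceptibility is about $1/\epsilon$, so a smoothly weighted sum of spins has variance about $N/\epsilon$. Exchanges give it quadratic variation at rate $N/L^2$, and the ratio is $L^2/\epsilon$. To show that no other observable is slower, we remove the interaction over an auxiliary time $t\in[0,1]$ and replace it with a random field. Ignoring noise, the covariance matrix of the spins then obeys
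\[
\frac{d}{dt}\Sigma=-\Sigma^2,
\]
so $\Sigma_t\approx1/(t+\epsilon)$, and a perturbation $w_t$ of the field is amplified by $\exp\int_0^1\Sigma_t\,dt\approx1/\epsilon$. Correlation inequalities give only $\Sigma_t\leq K/(t+\epsilon)$ for some constant $K$, which turns this into $\epsilon^{-K}$.

We avoid the loss with a device that resembles one in Foxall's study of the critical partner model \cite{fox}, whose infection density satisfies the same approximate equation. There the current number of infectives is replaced by its \emph{anticipated} value, which has no linear drift, and the fluctuations of the environment are summed over dyadic stages. Here we replace $w_t$ by the anticipated effect of the perturbation on the final spins. This is a martingale, and its fluctuations over dyadic stages form a geometric series, so $K$ affects only the constant. A second obstacle is that the correlation inequalities fail once $M$ is fixed. We deal with it by a local limit theorem for $M$ that holds in every external field, up to and including $\beta_c$.

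Several ideas are borrowed. The auxiliary process is Eldan's stochastic localization \cite{eldan}, in the form used for Ising models in \cite{bd,ce}. Running it at fixed magnetization, and finishing with the theorem of \cite{alov}, follows \cite{bbd}. Its linearization is studied for log-concave measures in \cite{ms,kl}. Our cumulant bounds rest on the recursion of Weitz \cite{weitz} and the inequality of Ding, Song and Sun \cite{dss}.

The argument has the following parts.
\begin{itemize}
\item In Section \ref{seccum} we bound third cumulants in an arbitrary external field.
\item In Section \ref{secmag} we prove the local limit theorem, and in Lemma \ref{equiv} we use it to compute the covariance matrix at fixed magnetization.
\item In Lemmas \ref{stage1}--\ref{stage3} we control the anticipated response over one stage, and in Proposition \ref{response} we sum over the stages.
\end{itemize}
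The upper bound is then deduced in Proposition \ref{ub}, and the lower bound is Proposition \ref{lb}.

\section{Definitions and Preliminaries}

Throughout, $d\geq5$ and $0\le\beta\leq\beta_c$, and the field $h\in\R^\Lambda$ is arbitrary unless we say otherwise. The letters $c,\gamma$ denote small positive constants and $C$ a large one. They depend only on $d$ and may change from line to line. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_q$ for the $\ell^q$ norm, $|u|$ for the vector with entries $|u_x|$, $e_x$ for a coordinate vector and $\one$ for the vector of ones. The derivative with respect to $h$ in direction $u$ is $\partial_u$.

\begin{definition}
For $\mu=\mu_{\beta,h}$ and $\nu=\nu_{\beta,h}$, let
\begin{itemize}
\item $m,\Sigma$ be the mean and covariance matrix of $\sigma$ under $\mu$, and $m^\nu,\Sigma^\nu$ those under $\nu$,
\item $\kappa(u,v,w)$ be the joint cumulant of $\ip u\sigma,\ip v\sigma,\ip w\sigma$ under $\mu$, and $\kappa(u,v)$ the vector with entries $\kappa(u,v,e_x)=\partial_u\partial_vm_x$, and
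\item $b=\Sigma\one$, $V=\Var_\mu M$, $U=1+V$ and $p=\sqrt U\,\mu(M=k)$.
\end{itemize}
Let $\tau$ be the matrix $\tau(x,y)=\mu_{\beta,0}(\sigma_x\sigma_y)$. The letter $\chi$ denotes any upper bound for its row sums, so $\chi\geq1$.
\end{definition}

For $x,y\in W\subseteq\Lambda$, consider the Ising model on $W$ alone with field $h$. Let $\ell^W_x(h)$ be the inverse hyperbolic tangent of the mean of $\sigma_x$, and let
\[
I_W(x,y)=\frac{\partial\ell_x^W}{\partial h_y}=\frac12\big(\E[\sigma_y\mid\sigma_x=1]-\E[\sigma_y\mid\sigma_x=-1]\big).
\]
We use the following known facts. The first is the infrared bound \cite{fss,sokal} and the second is due to Aizenman \cite{aiz}. In the third, the lower bound is the FKG inequality and the upper bound is \cite[Theorem 1.1]{dss}. Each is combined with Griffiths' inequality, by which zero-field correlations increase with $\beta$ and with the domain.

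\begin{lemma}\label{known}
We have
\[
\tau(x,y)\leq C(1+\|x-y\|)^{2-d},\qquad \sum_y\tau(x,y)\leq\frac C{\beta_c-\beta},\qquad 0\leq I_W(x,y)\leq\tau(x,y).
\]
\end{lemma}

Since $\Sigma(x,y)=(1-m_x^2)I_\Lambda(x,y)$, we have $0\leq\Sigma(x,y)\leq\tau(x,y)$ and $\|\Sigma\|\leq\chi$. By Cauchy--Schwarz, for any function $f$,
\begin{equation}\label{eqcs}
\|\Cov_\mu(f,\sigma)\|^2\leq\|\Sigma\|\Var_\mu f,\qquad\text{and in particular}\qquad\|b\|^2\leq\|\Sigma\|V.
\end{equation}
The first inequality also holds for $\nu$, with $\Sigma^\nu$. We need another bound on $\Sigma$, in which what matters is that $2/7<1/3$.

\begin{lemma}\label{norm}
$\|\Sigma\|\leq CU^{2/7}$.
\end{lemma}
\begin{proof}
Let $R=U^{1/7}$. The entries of $\Sigma$ with $\|x-y\|\leq R$ form a symmetric matrix with row sums at most $CR^2$. The other entries lie in $[0,CR^{-3}]$ and have sum at most $V$, so they form a matrix with Hilbert--Schmidt norm at most $C(R^{-3}V)^{1/2}\leq CR^2$.
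\end{proof}

We now define the auxiliary process. Let $A$ be the adjacency matrix of $\Lambda$ and let $Q=\beta(A+2d\,\mathrm{Id})$. This matrix is positive semidefinite, with nonnegative entries and row sums at most $C$. With $B$ a standard Brownian motion in $\R^\Lambda$, let
\[
dh_t=Qm_t\,dt+Q^{1/2}dB_t,\qquad h_0=h,\qquad \mu_t=\mu_{(1-t)\beta,h_t},\qquad \nu_t=\nu_{(1-t)\beta,h_t},\qquad 0\leq t\leq1.
\]
A subscript $t$ indicates a quantity computed from $\mu_t$ or $\nu_t$. The drift is a bounded Lipschitz function of $h_t$, so the solution is a well-defined Markov process. We denote its law by $\PP$ and the filtration by $(\mathcal F_t)$. Since $\beta_c-(1-t)\beta\geq\max(\beta_c-\beta,t\beta_c)$, Lemma \ref{known} gives a constant $K$ so that at time $t$ we may take $\chi$ to be
\begin{equation}\label{eqchi}
\chi_t=K/(t+\epsilon).
\end{equation}

We have $\mu_t(\sigma)\propto\mu_0(\sigma)\exp(\ip{h_t-h_0}\sigma-\frac t2\ip\sigma{Q\sigma})$, so It\^o's formula gives
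\begin{equation}\label{eqmart}
d\mu_t(f)=\ip{\Cov_{\mu_t}(f,\sigma)}{Q^{1/2}dB_t}.
\end{equation}
In particular $d\log\mu_t(e^{\ip u\sigma})=\ip\Delta{Q^{1/2}dB_t}-\frac12\ip\Delta{Q\Delta}dt$, where $\Delta$ is the change in $m_t$ when $u$ is added to $h_t$. Differentiating in $u$ at $0$, we find
\begin{equation}\label{eqsde}
\begin{aligned}
d\Sigma_t&=-\Sigma_tQ\Sigma_t\,dt+\kappa_t(\cdot,\cdot,Q^{1/2}dB_t),\\
dV_t&=-\ip{b_t}{Qb_t}\,dt+\ip{\kappa_t(\one,\one)}{Q^{1/2}dB_t},\\
d\kappa_t(\one,\one,\one)&=-3\ip{\kappa_t(\one,\one)}{Qb_t}\,dt+d(\text{martingale}).
\end{aligned}
\end{equation}

Let $\PP^\nu$ have density $Z_t=\mu_t(M=k)/\mu_0(M=k)$ with respect to $\PP$ on $\mathcal F_t$. By \eqref{eqmart}, $dZ_t=Z_t\ip{m^\nu_t-m_t}{Q^{1/2}dB_t}$. Girsanov's theorem then shows that
\[
dh_t=Qm_t^\nu\,dt+Q^{1/2}dB^\nu_t
\]
for a $\PP^\nu$-Brownian motion $B^\nu$, so \eqref{eqmart} holds with $\nu_t,B^\nu$ in place of $\mu_t,B$. Adding a multiple of $\one$ to the initial field does not change the law of $(\nu_t)$ under $\PP^\nu$. All of this applies equally when the process is started from a given field at a time $s>0$.

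\section{Third Cumulants}\label{seccum}

In this section we bound the noise coefficient $\kappa$ of \eqref{eqsde}. Let $y_1,\dots,y_n$ be the neighbours of $x$ in $W$, and let $\eta_i=\beta\sum_{j<i}e_{y_j}-\beta\sum_{j>i}e_{y_j}$. Weitz's recursion is
\begin{equation}\label{eqrec}
\ell^W_x(h)=h_x+\sum_{i=1}^ng\big(\ell^{W\setminus x}_{y_i}(h+\eta_i)\big),\qquad g(z)=\artanh(\tanh\beta\tanh z).
\end{equation}
Indeed, $e^{2(\ell^W_x-h_x)}$ is the ratio of the partition functions on $W\setminus x$ with extra field $+\beta$, respectively $-\beta$, at every $y_i$. Changing these signs one at a time gives \eqref{eqrec}. When $\beta=0$ the sum is absent. Otherwise, both $f=g$ and $f=\tanh$ have derivative proportional to $1/(\alpha+\cosh2z)$, with $\alpha=\cosh2\beta$ and $\alpha=1$ respectively. Hence
\begin{equation}\label{eqg}
\frac{f''}{f'}=-\frac{2\sinh2z}{\alpha+\cosh2z},\qquad \frac{f'''}{f'}-\frac32\Big(\frac{f''}{f'}\Big)^2=-2+\frac{2(\alpha^2-1)}{(\alpha+\cosh2z)^2}.
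\end{equation}
For real $z$ the first expression lies in $[-2,2]$, and the second, the Schwarzian derivative, is at least $-2$.

\begin{lemma}\label{tree}
For $u,w\in\R^\Lambda$,
\begin{equation}\label{eqtree3}
|\kappa(u,w)_x|\leq2\sum_y\tau(x,y)(\tau|u|)_y(\tau|w|)_y,
\end{equation}
and if $u\geq0$ then
\begin{equation}\label{eqtree4}
\kappa(u,u)_x^2\leq4(\tau u)_x\sum_y\tau(x,y)(\tau u)_y^3.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eqtree4} we may assume that every $u_x>0$. For a function $F$ of $h$ with $\partial_uF>0$, define
\[
\mathcal S[F]=\partial_u^3F-\frac32\frac{(\partial_u^2F)^2}{\partial_uF}.
\]
By Cauchy--Schwarz, $\mathcal S[F+G]\geq\mathcal S[F]+\mathcal S[G]$. Let $f$ be $g$ or $\tanh$, and let $\ell=\ell^W_x$. Lemma \ref{known} gives $|\partial_u\ell|\leq(\tau|u|)_x$, and $\partial_u\ell\geq u_x$ for positive $u$. The chain rule and \eqref{eqg} therefore give
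\begin{equation}\label{eqchain}
|\partial_u\partial_wf(\ell)|\leq f'(\ell)\big(|\partial_u\partial_w\ell|+2(\tau|u|)_x(\tau|w|)_x\big),\qquad
\mathcal S[f(\ell)]\geq f'(\ell)\big(\mathcal S[\ell]-2(\tau u)_x^3\big).
\end{equation}
We claim that for all $W,x,h$,
\[
|\partial_u\partial_wf(\ell)|\leq2f'(\ell)\sum_{y\in W}I_W(x,y)(\tau|u|)_y(\tau|w|)_y,\qquad
\mathcal S[f(\ell)]\geq-2f'(\ell)\sum_{y\in W}I_W(x,y)(\tau u)_y^3.
\]
Use induction on $|W|$. Differentiating \eqref{eqrec} gives $I_W(x,x)=1$, and $I_W(x,y)=\sum_ig'(\ell^{W\setminus x}_{y_i})I_{W\setminus x}(y_i,y)$ for $y\neq x$, with the $i$th term evaluated at $h+\eta_i$. Applying the induction hypothesis to each term of \eqref{eqrec} bounds $|\partial_u\partial_w\ell|$ and $\mathcal S[\ell]$ by the corresponding sums over $y\neq x$. Then \eqref{eqchain} supplies the term $y=x$.

With $W=\Lambda$ and $f=\tanh$, the first claim gives \eqref{eqtree3}. The second gives $\partial_u^3m_x\geq-2H$ in every field, where $H=\sum_y\tau(x,y)(\tau u)^3_y$. (At $h=0$ this is a case of the tree diagram bound of \cite{aiz}.) The function $F(r)=\partial_um_x(h+ru)$ takes values in $[0,(\tau u)_x]$, so for all real $r$,
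\[
(\tau u)_x\geq F(r)\geq rF'(0)-Hr^2.
\]
Taking $r=F'(0)/(2H)$ proves \eqref{eqtree4}.
\end{proof}

The natural size of a third cumulant of unit vectors is $\chi^{3/2}$. For $d\geq5$ we gain a power of $\chi$.

\begin{lemma}\label{gain}
Let $D(w)$ be the vector with entries $D_x(w)=\|\kappa(e_x,w)\|$. For $q=4$ and $q=\infty$,
\begin{equation}\label{eqD}
\|D(w)\|_q\leq C\chi^{3/2-\gamma}\|w\|_q.
\end{equation}
Moreover, if $\|u\|=1$ then
\begin{equation}\label{eqscalar}
|\kappa(u,u,\one)|\leq C\chi^{5/2}\qquad\text{and}\qquad|\kappa(u,u,u)|\leq C\chi^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
For each $x$ define the norm
\[
n_x(u)=\max\Big\{\chi^{-1}(\tau|u|)_x,\ \Big(\chi^{-4}\sum_y\tau(x,y)(\tau|u|)_y^3\Big)^{1/3}\Big\},
\]
which is increasing in $|u|$. By \eqref{eqtree4}, $|\kappa(u,u)_x|\leq2\chi^{5/2}n_x(u)^2$ for $u\geq0$. Polarizing, and then splitting into positive and negative parts, we obtain for all $u,w$
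\begin{equation}\label{eqpolar}
|\kappa(u,w)_x|\leq24\chi^{5/2}n_x(u)n_x(w).
\end{equation}
Since $\tau$ has norm at most $\chi$ on $\ell^q$ and on $\ell^{q/3}$, the vector $(n_x(w))_x$ has $\ell^q$ norm at most $2\|w\|_q$.

Let $R=\chi^{1/(4d)}$. We split the coordinates $x'$ of $\kappa(e_x,w)$ according to whether $\|x'-x\|\leq R$. By Lemma \ref{known},
\[
\sum_y\tau(x,y)^2\leq C,\qquad\sum_{\|y-x\|>R}\tau(x,y)^2\leq C/R.
\]
By \eqref{eqtree3}, the near coordinates contribute to $D_x(w)$ at most
\[
\sum_y\ \sum_{\|x'-x\|\leq R}\big(\tau(x,y)^2+\tau(x',y)^2\big)(\tau|w|)_y.
\]
The kernel acting on $\tau|w|$ has row and column sums at most $CR^d$, so this contribution has $\ell^q$ norm at most $C\chi^{5/4}\|w\|_q$.

For the far coordinates, let $u$ be a unit vector that vanishes within distance $R$ of $x$. By Cauchy--Schwarz, $(\tau|u|)_x\leq CR^{-1/2}$ and $\|\tau|u|\|_\infty\leq C$. Splitting the next sum at distance $R$ and using $\|\tau|u|\|\leq\chi$,
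\[
\sum_y\tau(x,y)(\tau|u|)_y^3\leq C\sum_y\tau(x,y)(\tau|u|)_y\leq C(R^2+R^{-1/2}\chi)\leq CR^{-1/2}\chi.
\]
Thus $n_x(u)\leq C\chi^{-1}R^{-1/6}$. By \eqref{eqpolar}, the far coordinates contribute at most $C\chi^{3/2}R^{-1/6}n_x(w)$, and \eqref{eqD} follows.

Since $n_x(u)\leq\|u\|_\infty$, \eqref{eqpolar} shows that the symmetric matrix $\kappa(\cdot,\cdot,\one)$ has absolute row sums at most $24\chi^{5/2}$. This gives the first part of \eqref{eqscalar}. For the second, the rows of $\tau$ have norm at most $C$ in $\ell^{7/4}$ and $\chi$ in $\ell^1$, hence at most $C\chi^{5/12}$ in $\ell^{4/3}$. Young's inequality for kernels gives $\|\tau u\|_4\leq C\chi^{5/12}\|u\|$. For nonnegative unit vectors $u,w$, \eqref{eqtree4}, Cauchy--Schwarz and H\"older now give
\[
\kappa(u,u,w)^2\leq4\ip w{\tau u}\,\|\tau w\|_4\|\tau u\|_4^3\leq C\chi^{8/3}.
\]
Polarizing and splitting signs completes the proof.
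\end{proof}

\section{Total Magnetization}\label{secmag}

Here we study the law of $M$ under $\mu$, and the effect of conditioning on it. Let $\bar M=M-\mu(M)$ and $\varphi(\theta)=\mu(e^{i\theta\bar M})$. The first lemma shows that $M$ is nearly Gaussian when $V$ is much larger than $\chi^3$.

\begin{lemma}\label{strip}
For each $x$, $|\kappa(\one,\one)_x|\leq C\chi^{3/2}b_x$. If $|\theta|\leq c\chi^{-3/2}$ then
\[
\varphi(\theta)=\exp\big(-\tfrac12V\theta^2+O(\chi^{3/2}V|\theta|^3)\big)\qquad\text{and}\qquad|\varphi(\theta)|\leq e^{-V\theta^2/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eqg}, $g$ extends analytically to $|\im z|\leq\pi/8$, with $g''/g'$ bounded. So for real $r$ and small $\psi>0$,
\[
g'(r+i\psi)=g'(r)\exp\big(i\psi g''(r)/g'(r)+O(\psi^2)\big).
\]
Both the modulus and the real part equal $g'(r)(1+O(\psi^2))$. Integrating the real part in $\psi$, we find $C_1$ so that for small $\im z>0$,
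\begin{equation}\label{eqpick}
\im g(z)\geq0,\qquad|g'(z)|\leq\big(1+C_1(\im z)^2\big)\frac{\im g(z)}{\im z}.
\end{equation}

Let $\rho=c\chi^{-3/2}$ with $c$ small. We claim that for all $W,x$ and real $h$, the function $\ell(\lambda)=\ell^W_x(h+\lambda\one)$ extends analytically to $|\im\lambda|\leq\rho$, and that for $\theta=\im\lambda\in(0,\rho]$ and $\psi=\im\ell(\lambda)$,
\begin{equation}\label{eqboot}
\theta\leq\psi\leq2\chi\theta,\qquad\theta|\ell'(\lambda)|\leq(1+\delta)\psi,\qquad\text{where }\delta=16C_1\chi^3\theta^2\leq1.
\end{equation}
Suppose this holds for smaller sets. The arguments of $g$ in \eqref{eqrec} have imaginary part in $(0,2c]$, so $\ell$ is analytic and $\psi\geq\theta$. By \eqref{eqpick},
\[
\theta|\ell'|\leq\theta+(1+4C_1\chi^2\theta^2)(1+\delta)(\psi-\theta)\leq(1+\delta)\psi-\delta\theta+8C_1\chi^2\theta^2\psi.
\]
So the bound on $\ell'$ holds wherever $\psi\leq2\chi\theta$. At such points $\partial_\theta\log(\psi/\theta)\leq\delta/\theta$, since $\partial_\theta\psi=\operatorname{Re}\ell'$. As $\theta\downarrow0$, $\psi/\theta$ tends to $\sum_yI_W(x,y)\leq\chi$. Integrating, $\psi/\theta\leq\chi e^{\delta/2}<2\chi$ up to the first $\theta$ at which $\psi=2\chi\theta$. There is thus no such $\theta$, and \eqref{eqboot} follows.

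Consequently $m_x(h+\lambda\one)=\sum_j\alpha_j\lambda^j$ is analytic for $|\lambda|\leq\rho$, with real coefficients, and has nonnegative imaginary part when $\im\lambda\geq0$. Also $\alpha_1=b_x$. We apply Rogosinski's classical argument: for $j\geq1$,
\[
\alpha_j\rho^j=\frac2\pi\int_0^\pi\im m_x(h+\rho e^{ir}\one)\sin(jr)\,dr\qquad\text{and}\qquad|\sin jr|\leq j\sin r,
\]
so $|\alpha_j|\leq j\rho^{1-j}b_x$. The case $j=2$ is the first statement. Summing over $x$ and integrating in $\lambda$ gives $\mu(e^{\lambda\bar M})=\exp(\frac12V\lambda^2+O(V|\lambda|^3/\rho))$ for $|\lambda|\leq\rho/2$, which gives the rest.
\end{proof}

The dependence on $\chi$ can be removed by running the auxiliary process. By Lemma \ref{norm} the law of $M$ should barely change before time $U^{-2/7}$, while Lemma \ref{strip} applies soon after time $U^{-1/3}$. We first use this to bound the fourth moment.

\begin{lemma}\label{fourth}
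We have $\mu(\bar M^4)\leq CU^2$, and
\begin{equation}\label{eqcoef}
\|b\|^2\leq CU^{9/7},\qquad\|\kappa(\one,\one)\|^2\leq CU^{16/7}.
\end{equation}
Start the process at time $s$, and let $T$ be the first time that $U_t\notin(U_s/2,2U_s)$. If $\delta=(t-s)U_s^{2/7}\leq1$ then
\begin{equation}\label{eqshort}
\E\sup_{s\leq r\leq t\wedge T}(V_r-V_s)^2\leq C\delta U_s^2,\qquad\PP(T\leq t)\leq C\delta,\qquad\E\big(\mu_{t\wedge T}(M)-\mu_s(M)\big)^2\leq C\delta U_s.
\end{equation}
\end{lemma}

\begin{proof}
Let $H\geq1$ be the least number such that $|\kappa(\one,\one,\one)|\leq(H+V)^{3/2}$ for all $\beta\leq\beta_c$ and all fields on $\Lambda$. It is finite because $|M|\leq N$. Within this proof let $U=H+V$.

Along the line $h+\lambda\one$, the function $U^{-1/2}$ is Lipschitz with constant $1/2$. So the variance of $M$ is at most $4U$ for $|\lambda|\leq U^{-1/2}$, and $\mu(\exp(\pm\bar M/\sqrt U))\leq e^2$. This gives $\mu(\bar M^4)\leq CU^2$. Since $\kappa(\one,\one)=\Cov_\mu(\bar M^2,\sigma)$, \eqref{eqcoef} follows from \eqref{eqcs} and Lemma \ref{norm}. Then \eqref{eqshort} follows from \eqref{eqmart}, \eqref{eqsde} and Doob's inequality. None of the constants depend on $H$.

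Take $s=0$ and $t=U^{-3/10}$, so that $\delta=U^{-1/70}$. Before time $T$, $\kappa_r(\one,\one,\one)$ has size at most $CU^{3/2}$ and drift of size at most $CU^{3/2+2/7}$. On $\{T>t\}$, Lemma \ref{strip} and \eqref{eqchi} bound its size at time $t$ by $Ct^{-3/2}U=CU^{29/20}$. Optional stopping at $t\wedge T$ gives
\[
|\kappa(\one,\one,\one)|\leq C\delta U^{3/2}+CU^{29/20}\leq CU^{3/2-1/70}.
\]
If $H$ exceeded a large constant, the right side would be at most $(U/2)^{3/2}\leq(H/2+V)^{3/2}$, contrary to minimality. So $H\leq C$. The fourth moment bound therefore holds with $U=1+V$, and its consequences follow as above.
\end{proof}

We can now prove the local limit theorem.

\begin{proposition}\label{llt}
If $V\geq1$ then
\[
\Big|\sqrt V\,\mu(M=k)-\sqrt{2/\pi}\,e^{-(k-\mu(M))^2/(2V)}\Big|\leq CV^{-\gamma}.
\]
For any value of $V$ we have $p\leq C$, and if $\mu(M)=k$ then $p\geq c$.
\end{proposition}

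\begin{proof}
For the first statement we may assume that $V$ is large. We use the inversion formula
\[
\mu(M=k)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-i\theta(k-\mu(M))}\varphi(\theta)\,d\theta
\]
and the identity $\varphi(\theta)=\E[e^{i\theta(\mu_t(M)-\mu(M))}\varphi_t(\theta)]$, which follows from \eqref{eqmart}. Let $\alpha=1/1000$.

First let $|\theta|\leq U^{-1/2+\alpha}$, and take $t=U^{-3/10}$. Lemma \ref{strip} applies to $\varphi_t(\theta)$. Together with \eqref{eqshort}, where $\delta=U^{-1/70}$, it gives
\[
|\varphi(\theta)-e^{-V\theta^2/2}|\leq C\big(\delta+|\theta|\sqrt{\delta U}+\theta^2\sqrt\delta\,U+|\theta|^3U^{29/20}\big)\leq CU^{2\alpha-1/140}.
\]
This range contributes the Gaussian term, with error $O(U^{-1/2+3\alpha-1/140})$, and $3\alpha<1/140$.

Next let $U^{-1/2+\alpha}\leq|\theta|\leq U^{-1/5}$. Take $t=C|\theta|^{2/3}$, with $C$ so large that Lemma \ref{strip} gives $|\varphi(\theta)|\leq\E e^{-V_t\theta^2/4}$. By \eqref{eqsde} and \eqref{eqcoef}, $R_r=U_r^{-2/7}$ has drift at most $C$ and quadratic variation rate at most $CR_r$. Let $R^*=(U^\alpha/\theta^2)^{-2/7}$. Then $R_0\leq R^*/2$, and
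\[
R^*/t\geq cU^{-2\alpha/7}|\theta|^{-2/21}\geq cU^\alpha.
\]
By the exponential martingale inequality, $R_r$ reaches $R^*$ by time $t$ with probability at most $e^{-cR^*/t}$. Otherwise $U_t\theta^2\geq U^\alpha$. Hence $|\varphi(\theta)|\leq Ce^{-cU^\alpha}$.

Finally let $U^{-1/5}\leq|\theta|\leq\pi/2$. Choose $\sigma^*$ with $h_x\sigma^*_x\geq0$ for all $x$, and call $x$ a defect if $\sigma_x\neq\sigma^*_x$. Let $q_x=e^{-2|h_x|}$ and $S=\sum_xq_x$. Given all other spins, the odds of a defect at $x$ lie between $cq_x$ and $Cq_x$. The FKG inequality and the second moment of the number of defects then give
\[
cS\leq V\leq C(S+S^2).
\]
One of the two parity classes of $\Lambda$ carries at least half of $S$. Given the other class, its spins are independent with variances at least $cq_x$. Thus $|\varphi(\theta)|\leq e^{-cS\theta^2}\leq e^{-cU^{1/10}}$, which completes the proof of the first statement.

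The bounds on $p$ follow, except for the lower bound when $V\leq C$. In that case $S\leq C$, so $\mu(\sigma^*)\geq\prod_x(1+Cq_x)^{-1}\geq c$. By symmetry assume $k=M(\sigma^*)+2j$ with $j\geq0$. Let $\pi_x\leq\min(1,Cq_x)$ be the probabilities of a defect at the sites where $\sigma^*_x=-1$. Since $\mu(M)=k$, we have $j\leq\sum\pi_x\leq C$. Summing over sets $J$ of such sites,
\[
\mu(M=k)\geq c^j\mu(\sigma^*)\sum_{|J|=j}\prod_{x\in J}\pi_x\geq\frac{c^j\mu(\sigma^*)}{j!}\prod_{i=0}^{j-1}\Big(\sum_x\pi_x-i\Big)\geq c^j\mu(\sigma^*).\qedhere
\]
\end{proof}

It follows that fixing $M$ changes the covariance almost as it would for a Gaussian vector.

\begin{lemma}\label{equiv}
We have
\[
\big\|\Sigma^\nu-(\Sigma-bb^\top/U)\big\|\leq C\chi^{1-\gamma}/p^2\qquad\text{and}\qquad\|\Sigma^\nu\|\leq C\chi.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first, after adding a multiple of $\one$ to $h$ so that $\mu(M)=k$. For the first, enlarging $\chi$ by a constant, we may assume it is large. Fix a unit vector $u$. In each case below $X$ is a multiple of $\ip u{\sigma-m}$, and a superscript $\lambda$ refers to $\mu$ tilted by $e^{\lambda X}$.

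Suppose $V\leq\chi^{16/5}$, and let $X=U^{-1/7}\ip u{\sigma-m}$. By \eqref{eqcoef}, $|\partial_\lambda U^\lambda|\leq CU^{-1/7}(U^\lambda)^{8/7}$, so $U/2\leq U^\lambda\leq2U$ for $|\lambda|\leq c$. On this interval the variance of $X$ is at most $C$ by Lemma \ref{norm}, so $\mu(e^{\lambda X})\leq C$. By Proposition \ref{llt},
\[
\nu(e^{\lambda X})=\mu(e^{\lambda X})\frac{\mu^\lambda(M=k)}{\mu(M=k)}\leq C/p.
\]
Hence $\nu(X^2)\leq C/p$, and $\|\Sigma^\nu\|\leq CU^{2/7}/p$. The other two matrices have norm at most $CU^{2/7}$. Since $U^{2/7}\leq C\chi^{32/35}$ and $p\leq C$, this case is done.

Suppose $V>\chi^{16/5}$, and let $X=\chi^{-1/2}\ip u{\sigma-m}$ and $Y=\bar M/\sqrt V$. By Lemma \ref{strip} and \eqref{eqcs}, $|\partial_\lambda\sqrt{V^\lambda}|\leq C\chi^{3/2}$, so $V^\lambda/V=1+O(\chi^{-1/10})$ for $|\lambda|\leq1$. By \eqref{eqscalar}, the joint cumulants of $(X,X,X)$ and of $(X,X,Y)$ are $O(\chi^{-1/10})$ in every field. Let $\zeta=(k-\mu(M))/\sqrt V$ and $\varrho=\Cov_\mu(X,Y)$, and note that $\varrho^2\leq\Var_\mu X\leq1$. Define
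\[
F(\lambda)=\sqrt V\,\mu(e^{\lambda X};M=k),\qquad G(\lambda)=\sqrt{2/\pi}\,\exp\big(\tfrac12\lambda^2\Var_\mu X-\tfrac12(\zeta-\varrho\lambda)^2\big).
\]
Proposition \ref{llt}, applied to $\mu^\lambda$, gives $F=G+O(\chi^{-\gamma})$ on $[-1,1]$, uniformly in $\zeta$. The first three derivatives of $F$ and $G$ are bounded on $[-\frac12,\frac12]$; for $F$, use $|X|^je^{\lambda X}\leq C\cosh X$. Taking finite differences with step $\chi^{-\gamma/3}$, we see that $F,F',F''$ agree with $G,G',G''$ at $0$ up to $O(\chi^{-\gamma/3})$. At $0$ we also have
\[
FF''-(F')^2=F^2\Var_\nu X,\qquad GG''-(G')^2=G^2(\Var_\mu X-\varrho^2),\qquad F\geq p/2.
\]
Therefore $\Var_\nu X=\Var_\mu X-\varrho^2+O(\chi^{-\gamma/3}/p^2)$. Multiplying by $\chi$ gives the claim with $V$ in place of $U$, and this replacement costs at most $\chi/U\leq1$.
\end{proof}

\section{Relaxation Time}\label{secrel}

We now follow a perturbation of the field. Start the process from a given field at time $s$, and fix $u\in\R^\Lambda$. Under $\PP$, define the \emph{response} $w_t$ and the \emph{anticipated response} $a_t$ by
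\[
w_s=u,\qquad\frac{d}{dt}w_t=Qa_t,\qquad a_t=\Sigma_tw_t.
\]
For any $f$, \eqref{eqmart} and the product rule show that $v_t=\Cov_{\mu_t}(f,\sigma)$ has drift $-\Sigma_tQv_t$. Hence $\ip{v_t}{w_t}$ is a martingale. Taking $f=\sigma_x$ gives $a_t=\E[a_1\mid\mathcal F_t]$, which explains the name. Under $\PP^\nu$ we define $w^\nu_t,a^\nu_t,v^\nu_t$ in the same way from $\nu_t$, and they have the same properties.

A \emph{stage} is a time interval $[s,\min(2s+\epsilon,1)]$. In the next three lemmas the process starts at $s$, the time $t$ lies in the stage, and $\chi=\chi_s$. Thus $t-s\leq K/\chi$. We first work without the constraint on $M$.

\begin{lemma}\label{stage1}
We have $\E\|a_t-a_s\|^2\leq C\chi^{2-\gamma}\|u\|^2$. If $u=\one$ then also $\E\|a_t-a_s\|^2\leq C\chi^{1-\gamma}V_s$.
\end{lemma}

\begin{proof}
By Gronwall's inequality, $\|w_t\|_q\leq C\|u\|_q$ for $1\leq q\leq\infty$. In particular $\|a_t-a_s\|_1\leq C\chi\|u\|_1$. By \eqref{eqsde}, $da_t(x)=\ip{\kappa_t(e_x,w_t)}{Q^{1/2}dB_t}$. The Burkholder--Davis--Gundy inequality and \eqref{eqD} give
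\[
\E\|a_t-a_s\|_4^4\leq C(t-s)\int_s^t\E\|D(w_r)\|_4^4\,dr\leq C\chi^{4-4\gamma}\|u\|_4^4.
\]
The map $u\mapsto a_t-a_s$ is linear, so Riesz--Thorin interpolation between the exponents $1$ and $4$ proves the first bound.

If $u=\one$ then $w_t\geq0$, since $Q$ and $\Sigma_t$ have nonnegative entries. So $a_t(x)$ is a nonnegative continuous martingale started at $b_s(x)$. By \eqref{eqD} with $q=\infty$, its quadratic variation over the stage is at most $\Gamma^2$, where $\Gamma=C\chi^{1-\gamma}$. Write it as a time-changed Brownian motion, and let $H$ be the time at which that motion hits $0$. The quadratic variation is also at most $H$, and $\PP(H>r)\leq b_s(x)/\sqrt r$. Hence
\[
\E(a_t(x)-a_s(x))^2\leq\E\min(H,\Gamma^2)\leq2\Gamma b_s(x).
\]
Summing over $x$ proves the second bound.
\end{proof}

Next we show that $\Sigma_t$ stays close to the solution of its equation without noise. Let
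\[
\bar\Sigma_t=\Sigma_s^{1/2}\big(\mathrm{Id}+(t-s)\Sigma_s^{1/2}Q\Sigma_s^{1/2}\big)^{-1}\Sigma_s^{1/2},\qquad\bar b_t=\bar\Sigma_t\one,\qquad\bar V_t=\ip\one{\bar b_t}.
\]
Then $\frac d{dt}\bar\Sigma_t=-\bar\Sigma_tQ\bar\Sigma_t$, and $c\Sigma_s\leq\bar\Sigma_t\leq\Sigma_s$ as quadratic forms. In particular $\|\bar b_t\|^2\leq\|\Sigma_s\|V_s$.

\begin{lemma}\label{stage2}
For each fixed $u$,
\[
\E\|(\Sigma_t-\bar\Sigma_t)u\|^2\leq C\chi^{2-\gamma}\|u\|^2\qquad\text{and}\qquad\E\|b_t-\bar b_t\|^2\leq C\chi^{1-\gamma}V_s.
\]
With probability at least $1-C\chi^{-\gamma}$, $|V_t-\bar V_t|<\chi^{-\gamma}U_s$ throughout the stage.
\end{lemma}

\begin{proof}
Let $P=\mathrm{Id}+(t-s)Q\Sigma_s$. Then $\bar\Sigma_tP=\Sigma_s$, and $P^{-1}=\mathrm{Id}-(t-s)Q\bar\Sigma_t$ has norm at most $C$. Since $w_t-Pu=\int_s^tQ(a_r-a_s)\,dr$,
\[
(\Sigma_t-\bar\Sigma_t)Pu=(a_t-a_s)-\Sigma_t\int_s^tQ(a_r-a_s)\,dr.
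\]
Applying Lemma \ref{stage1} with $P^{-1}u$ in place of $u$ gives the first bound. For the second, write $\one=P\one-(t-s)Qb_s$. Use the second part of Lemma \ref{stage1} for $P\one$, and the first bound for $(t-s)Qb_s$, whose squared norm is at most $CV_s/\chi$.

For the last statement we may assume that $\chi$ is large. Suppose $V_s>\chi^{16/5}$. Since $V_t$ is a supermartingale, $\E\|b_t\|^2\leq\chi V_s$. The drift of $V_t-\bar V_t$ is $-\ip{b_t-\bar b_t}{Q(b_t+\bar b_t)}$, and by Lemma \ref{strip} its quadratic variation rate is at most $C\chi^3\|b_t\|^2$. Therefore
\[
\E\sup_t|V_t-\bar V_t|\leq C\chi^{-\gamma/2}V_s+C\sqrt{\chi^3V_s}\leq C(\chi^{-\gamma/2}+\chi^{-1/10})V_s.
\]
If instead $V_s\leq\chi^{16/5}$, then \eqref{eqshort} applies to the whole stage with $\delta\leq C\chi^{-3/35}$, and $|\bar V_t-V_s|\leq C\chi^{-3/35}U_s$ by Lemma \ref{norm}. In both cases Markov's inequality gives the claim, with a smaller $\gamma$.
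\end{proof}

We can now impose the constraint. The point is that within one stage, the density of $\PP^\nu$ with respect to $\PP$ is bounded outside a rare event.

\begin{lemma}\label{stage3}
$\E^\nu\|a^\nu_t-a^\nu_s\|^2\leq C\chi^{2-\gamma}\|u\|^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{equiv}, $\|\Sigma^\nu_t\|\leq C\chi$, so we may assume that $\chi$ is large. Add a multiple of $\one$ to $h_s$ so that $\mu_s(M)=k$; then $c\leq p_s\leq C$. Fix a $\gamma$ for which Lemmas \ref{equiv} and \ref{stage2} hold. Let $T$ be the first time in the stage that $|V_t-\bar V_t|\geq\chi^{-\gamma}U_s$, with $T=\infty$ if there is none.

For $t\leq T$ we have $U_t\asymp1+\bar V_t\asymp U_s$. So the density $Z_t=\mu_t(M=k)/\mu_s(M=k)$ satisfies $Z_t\asymp p_t\leq C$, by Proposition \ref{llt}. The event $\mathcal G=\{T>t,\ Z_t\geq\chi^{-\gamma/4}\}$ therefore has
\[
\PP^\nu(\mathcal G^c)\leq\E[Z_T;T\leq t]+\chi^{-\gamma/4}\leq C\chi^{-\gamma/4}.
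\]
Define the deterministic matrix $\tilde\Sigma_t=\bar\Sigma_t-\bar b_t\bar b_t^\top/(1+\bar V_t)$, which has norm at most $\chi$. On $\mathcal G$, Lemma \ref{equiv} gives, for a fixed unit vector $v$,
\[
\|(\Sigma^\nu_t-\tilde\Sigma_t)v\|\leq C\chi^{1-\gamma/2}+\|(\Sigma_t-\bar\Sigma_t)v\|+C\sqrt{\chi/U_s}\,\|b_t-\bar b_t\|.
\]
On $\mathcal G$ we use $Z_t\leq C$ and Lemma \ref{stage2}, and on $\mathcal G^c$ we bound the left side by $C\chi$. This gives
\begin{equation}\label{eqconc}
\E^\nu\|(\Sigma^\nu_t-\tilde\Sigma_t)v\|^2\leq C\chi^{2-\gamma/4}.
\end{equation}

Let $\tilde w$ solve $\frac d{dt}\tilde w_t=Q\tilde\Sigma_t\tilde w_t$ with $\tilde w_s=u$. It is deterministic, and $\|\tilde w_t\|\leq C\|u\|$. Put
\[
\xi_t=a^\nu_t-\tilde\Sigma_t\tilde w_t=\Sigma^\nu_t(w^\nu_t-\tilde w_t)+(\Sigma^\nu_t-\tilde\Sigma_t)\tilde w_t,
\]
and note that $w^\nu_t-\tilde w_t=\int_s^tQ\xi_r\,dr$. By \eqref{eqconc} and Gronwall's inequality, $\E^\nu\|\xi_t\|^2\leq C\chi^{2-\gamma/4}\|u\|^2$. Finally, $a^\nu_s$ is the mean of $a^\nu_t$, so $\E^\nu\|a^\nu_t-a^\nu_s\|^2\leq\E^\nu\|\xi_t\|^2$.
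\end{proof}

Summing over the stages, we find that the response grows only as much as the heuristic predicts.

\begin{proposition}\label{response}
From any starting time $s\in[0,1]$ and any field, $\E^\nu\|w^\nu_1\|^2\leq C\|u\|^2/(s+\epsilon)^2$.
\end{proposition}

\begin{proof}
Let $s_0=s$ and $s_{j+1}=\min(2s_j+\epsilon,1)$, stopping when $s_j=1$. Define
\[
Y_j=\E^\nu\|a^\nu_{s_j}\|^2+\|u\|^2/(s+\epsilon)^2.
\]
By Lemma \ref{equiv}, $Y_0\leq C\|u\|^2/(s+\epsilon)^2$. Since $w^\nu_t=u+\int_s^tQa^\nu_r\,dr$ and $\E^\nu\|a^\nu_r\|^2$ is nondecreasing,
\begin{equation}\label{eqwY}
\E^\nu\|w^\nu_{s_j}\|^2\leq C(s_j+\epsilon)^2Y_j.
\end{equation}
Martingale increments are orthogonal, so the Markov property and Lemma \ref{stage3} give
\[
Y_{j+1}\leq Y_j+C(s_j+\epsilon)^{\gamma-2}\,\E^\nu\|w^\nu_{s_j}\|^2\leq\big(1+C(s_j+\epsilon)^\gamma\big)Y_j.
\]
The numbers $s_j+\epsilon$ are bounded, and they double at each step but the last. Hence $\sum_j(s_j+\epsilon)^\gamma\leq C$ and $Y_j\leq CY_0$ for all $j$. Now use \eqref{eqwY} at $s_j=1$.
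\end{proof}

This gives a Poincar\'e inequality in which any two spins may be exchanged. From here on, $h$ comes from a boundary condition, so exchanging two spins changes $\nu(\sigma)$ by a bounded factor.

\begin{proposition}\label{global}
For every $f$,
\[
\Var_\nu f\leq\frac C{\epsilon N}\sum_{x,y\in\Lambda}\nu\big((\nabla_{xy}f)^2\big).
\]
\end{proposition}

\begin{proof}
Run the process from time $0$ under $\PP^\nu$. Given $\mathcal F_s$, take $u=v^\nu_s$, so that $\|v^\nu_s\|^2=\E^\nu[\ip{v^\nu_1}{w^\nu_1}\mid\mathcal F_s]$. By Cauchy--Schwarz and Proposition \ref{response},
\[
\E^\nu\|v^\nu_s\|^2\leq C(s+\epsilon)^{-2}\,\E^\nu\|v^\nu_1\|^2.
\]
By \eqref{eqcs} and Lemma \ref{equiv}, $\|v^\nu_1\|^2\leq C\Var_{\nu_1}f$. Using \eqref{eqmart} for $\nu_t$,
\begin{equation}\label{eqkeep}
\Var_\nu f=\E^\nu\Var_{\nu_1}f+\int_0^1\E^\nu\ip{v^\nu_s}{Qv^\nu_s}\,ds\leq\frac C\epsilon\,\E^\nu\Var_{\nu_1}f.
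\end{equation}

Identify $\sigma$ with its set of plus spins, which has size $j=(N+k)/2$. By symmetry assume $j\leq N/2$. For $|S|=j-1$, let $\Omega_S$ be the collection of $j$-sets containing $S$. For a measure $\pi$ on $j$-sets define
\[
\mathcal D(\pi)=\sum_S\pi(\Omega_S)\Var_\pi(f\mid\Omega_S)=\sum_S\min_{r\in\R}\pi\big((f-r)^2;\Omega_S\big).
\]
This is $j$ times the Dirichlet form of the down-up walk, which deletes a uniform element and then resamples from $\pi$ given the remaining ones. By \cite[Theorem 1.1]{alov}, that walk has spectral gap at least $1/j$ whenever $\pi$ is strongly log-concave, and in particular when $\pi$ is a product measure conditioned on having $j$ elements. The measure $\nu_1$ is of this form, so $\Var_{\nu_1}f\leq\mathcal D(\nu_1)$.

Since $\mathcal D$ is concave and $\E^\nu\nu_1=\nu$, we have $\E^\nu\mathcal D(\nu_1)\leq\mathcal D(\nu)$. Each $\Omega_S$ has at least $N/2$ elements, with comparable $\nu$-weights. Writing the conditional variance as a sum over pairs gives $\mathcal D(\nu)\leq(C/N)\sum_{x,y}\nu((\nabla_{xy}f)^2)$. Together with \eqref{eqkeep} this is the claim.
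\end{proof}

To return to nearest-neighbour exchanges we use the moving particle lemma; see \cite{sy}. We include a proof, which follows the induction used for site disorder in \cite{quastel}.

\begin{lemma}\label{moving}
If $x_0,\dots,x_n$ is a self-avoiding path in $\Lambda$, then
\[
\nu\big((\nabla_{x_0x_n}f)^2\big)\leq Cn\sum_{i=1}^n\nu\big((\nabla_{x_{i-1}x_i}f)^2\big).
\]
\end{lemma}

\begin{proof}
Let $\pi$ be $\nu$ conditioned on the spins at odd sites. It is proportional to $\exp(\sum_y\alpha_y\sigma_y)$ on configurations of the even sites with a fixed sum, where $\alpha_y\in\beta\{-2d,\dots,2d\}$. Let $\rho(x,y)=\pi((\nabla_{xy}f)^2)^{1/2}$. The exchange of $x$ and $y$ is the composition of the exchanges $xx'$, $x'y$, $xx'$, and each changes the measure by a bounded factor. Hence
\begin{equation}\label{eqtri}
\rho(x,y)\leq C\big(\rho(x,x')+\rho(x',y)\big).
\end{equation}
The same holds for arbitrary sites with $\nu$ in place of $\pi$.

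Let $y_0,\dots,y_l$ be distinct even sites. We claim that if $\alpha$ takes at most $j$ values on $y_1,\dots,y_{l-1}$, then
\[
\rho(y_0,y_l)^2\leq C_j\,l\sum_{i=1}^l\rho(y_{i-1},y_i)^2.
\]
This is trivial for $j=0$. Otherwise choose one of the values, and let $i_1<\dots<i_r$ be the interior indices where it occurs. Exchanges among these sites preserve $\pi$, so $\rho(y_{i_1},y_{i_r})\leq2\sum_{q=1}^{r-1}\rho(y_{i_q},y_{i_{q+1}})$. With $i_0=0$ and $i_{r+1}=l$, \eqref{eqtri} gives $\rho(y_0,y_l)\leq C\sum_{q=0}^r\rho(y_{i_q},y_{i_{q+1}})$. The induction hypothesis applies to each term, and Cauchy--Schwarz gives the claim.

Apply the claim to the even sites of the path, with $j=4d+1$, and average over the odd spins. Then use \eqref{eqtri} for $\nu$ on each step of length two and at the two ends.
\end{proof}

The upper bound of Theorem \ref{main} follows quickly.

\begin{proposition}\label{ub}
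For every boundary condition and every $k$, $\trel\leq CL^2/\epsilon$.
\end{proposition}

\begin{proof}
Join $x$ to $y$ by the path that corrects one coordinate at a time, in order. These paths have length at most $CL$, and each edge lies on at most $CLN$ of them. Lemma \ref{moving} gives $\sum_{x,y}\nu((\nabla_{xy}f)^2)\leq CL^2N\mathcal E(f)$. Now use Proposition \ref{global} and \eqref{eqgap}.
\end{proof}

It remains to prove the lower bound, for which we need two more results. Duminil-Copin and Panis \cite{dcp} proved that for $d\geq5$ the critical two-point function on $\Z^d$ is comparable to $\|x-y\|^{2-d}$. Given this, \cite[Theorem 1]{cjn} states that the same is true in a box of radius $r$ with free boundary conditions, for distinct $x,y$ in the concentric box of radius $cr$.

\begin{proposition}\label{lb}
If $h=0$, $\epsilon\leq c$ and $|k|\leq\sqrt{N/\epsilon}$, then $\trel\geq cL^2/\epsilon$.
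\end{proposition}

\begin{proof}
Let $S_r(\beta)=\sum_y\E[\sigma_0\sigma_y]$, for the zero-field model on the box of radius $r$. By the results just quoted, $S_r(\beta_c)\geq cr^2$. Lebowitz's inequality \cite{leb} states that in zero field
\[
\Cov(\sigma_0\sigma_y,\sigma_x\sigma_{x'})\leq\E[\sigma_0\sigma_x]\E[\sigma_{x'}\sigma_y]+\E[\sigma_0\sigma_{x'}]\E[\sigma_x\sigma_y].
\]
With Lemma \ref{known} it gives $S_r'(\beta)\leq Cr^4$, so $S_r(\beta)\geq cr^2-C\epsilon r^4$. Let $\delta$ be small, let $\epsilon$ be small in terms of $\delta$, and take $r=\lfloor\delta\epsilon^{-1/2}\rfloor$. Then $S_r(\beta)\geq c\delta^2/\epsilon$, with $c$ independent of $\delta$, and $r\leq R:=\lfloor\delta L\rfloor$.

Place at least $c\delta^{-d}$ disjoint boxes of radius $3R$ in $\Lambda$. Let $u_j:\Lambda\to[0,1]$ be supported in the $j$th box, equal to $1$ on the concentric box of radius $2R$, and vary by at most $1/R$ along each edge. Since $h=0$ we have $\Sigma=\tau$. By Griffiths' inequality, $(\tau u_j)_x\geq S_r(\beta)$ on the concentric box of radius $R$. Using also the orthogonality of the $u_j$ and \eqref{eqcs},
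\[
V\geq\sum_j\ip{u_j}{\Sigma u_j}\geq c\delta^2N/\epsilon,\qquad\sum_j\frac{\ip b{u_j}^2}U\leq\frac{\|b\|^2}U\max_j\|u_j\|^2\leq C\delta^dN/\epsilon.
\]
Fix $\delta$ so that the last bound is at most half of $c\delta^2N/\epsilon$, and absorb $\delta$ into the constants. We have $\mu(M)=0$ and $k^2\leq CV$, so Proposition \ref{llt} gives $p\geq c$ for small $\epsilon$. By Lemma \ref{equiv} with $\chi=K/\epsilon$,
\[
\sum_j\Var_\nu\ip{u_j}\sigma\geq cN/\epsilon-CN/\epsilon^{1-\gamma}\geq cN/(2\epsilon)
\]
once $\epsilon$ is small. The number of boxes is bounded, so some $f=\ip{u_j}\sigma$ has $\Var_\nu f\geq cN/\epsilon$. Since $\mathcal E(f)\leq CN/L^2$, the result follows from \eqref{eqgap}.
\end{proof}

\end{document}
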